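\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumerate}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\fset}{\mathbb F}
\newcommand{\ep}{{\varepsilon}}
\newcommand{\balpha}{{\alpha^*}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\be}{{\mathbf e}}
\DeclareMathOperator{\rend}{end}

\title{Tree Codes at the Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an effective construction of infinite tree codes, over alphabets of constant size, whose rate and distance come arbitrarily close to the Singleton bound. The codes can be list decoded up to capacity in deterministic polynomial time. On the binary tree they achieve distance $\delta$ with $2^{(1+o(1))/(1-\delta)}$ labels as $\delta \to 1$, which is the optimal exponent. We also obtain an effective, asymptotically good binary tree code with four labels, the fewest possible. No conjecture is needed.
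\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A tree code labels the vertices of a rooted tree so that any two paths, once they part, carry different labels a constant fraction of the time. Schulman~\cite{Schulman93,Schulman96} proved that a constant number of labels suffices, and used this to protect interactive protocols against noise. His proof gives no efficient way to compute the labels. Moore and Schulman~\cite{MS} proposed an effective construction, meaning one in which each label is computed deterministically in time polynomial in its depth, and showed that it is asymptotically good if a conjecture on exponential sums holds.

Unconditional progress went through a polylogarithmic number of labels~\cite{CHS} and then a sublogarithmic number~\cite{BCY}. Very recently Dittmer and Ostrovsky~\cite{DO} and, independently, Wang~\cite{Wang} obtained effective codes with constant alphabet and constant distance. Their rates and distances are small constants. Wang's code, for instance, spends $528$ bits on each input bit, has distance at least $1/6144$, and is decoded in near-linear time when at most a $1/6144$ fraction of each suffix is corrupted.

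It remains to ask how good an effective tree code can be. If each step carries $k$ input bits and an $m$-bit label, the distance cannot exceed $1-k/m$; this is the Singleton bound. We show that for every $\eta>0$, every $m$ that is large enough in terms of $\eta$, and \emph{every} $k$, there is an effective linear tree code of distance at least
\[
1-(1+\eta)\,\frac km \, .
\]
Moreover, given any received word, one can list in polynomial time all the paths that agree with it on at least a $(1+\eta)k/m$ fraction of every suffix. With any constant below $k/m$ in place of this fraction, the list can be exponentially long. Taking $k$ proportional to $m$ gives rate $R$ and distance $1-R-\ep$ over a constant alphabet. Taking $k=1$ gives binary tree codes of distance near $1$ with asymptotically optimal label length.

Constructions such as~\cite{DO,Wang} give up a constant factor in three places: in the underlying large-alphabet code, in concatenating it with a block code, and in sending codes for different scales side by side. We remove each loss separately. For the first, we replace their dyadic intervals by a denser family, which lets the decoder divide the received symbols among pieces of the input according to where the errors fell. For the second, we stagger several copies of the outer code, so that a partly corrupted block yields a proportionate part of its contents. For the third, we add the codes for different scales together, in such a way that any chosen one can be peeled off.

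Outline of the paper: Sec.~\ref{sec:prelim} gives definitions and states the main result, Theorem~\ref{thm:main}. Sec.~\ref{sec:block} prepares the block codes we need. Sec.~\ref{sec:outer} constructs and decodes a code with labels of $O(\log^2 n)$ bits at depth $n$, and Sec.~\ref{sec:reduce} shrinks its alphabet to constant size. Sec.~\ref{sec:construction} assembles the tree code. In Sec.~\ref{sec:connex} we deduce the result on four labels and say what is left open, which includes the conjecture of~\cite{MS} itself.

\subsection{Other literature}
The code of Sec.~\ref{sec:outer} builds directly on~\cite{DO,Wang}. Both papers shift vector-valued inputs by an amount determined by the common binary prefix of two addresses; sums of shifted vectors were used earlier by Yankovitz~\cite{Yankovitz}. Recovering one coefficient at a time, in an order determined by offsets, is the method of~\cite{Wang}. We bound the branching of our decoder by the argument that Gopalan, Guruswami and Raghavendra~\cite{GGR} gave for interleaved codes. The staggering in Sec.~\ref{sec:reduce} adapts Foschini's diagonal layering for multi-antenna channels~\cite{Foschini}, with nested inner codes as in generalized concatenation~\cite{BZ}. Covering short distances by overlapping windows, and unbounded depth by overlapping horizons, follows~\cite{CHS,BCY}.

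Over alphabets that grow with the depth, the Singleton bound for tree codes was studied in~\cite{Pudlak,BH}. Distance near $1$ is the regime used by Braverman and Rao~\cite{BR} for interactive coding at error rate near $1/4$. List decoding of tree codes under a condition on suffixes was introduced by Braverman and Efremenko~\cite{BE}, whose codes are random. Cohen and Samocha~\cite{CS} proved that asymptotically good binary tree codes exist with four labels but not with three.

\section{Preliminaries}
\label{sec:prelim}

Intervals are sets of integers, and logarithms are to base $2$. The $2^k$-ary tree has $L_T=(\fset_2^k)^T$ as its set of vertices at level $T$. If $x=(x_0,\ldots,x_{T-1})$ and $x'$ in $L_T$ first differ in position $p$, their tree distance is $d(x,x')=T-p$. A code $\alpha$ gives each vertex other than the root a label in $\Sigma=\fset_2^m$, and $\balpha(x) \in \Sigma^T$ is the sequence of labels along the path to $x$, so that $\balpha(x)_t=\alpha(x_0,\ldots,x_t)$. The code has \emph{distance} $\delta$ if the Hamming distance $d_\Sigma$ satisfies
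\[
d_\Sigma\big(\balpha(x),\balpha(x')\big) \ge \delta \, d(x,x')
\]
for all $T$ and all $x,x' \in L_T$. It is \emph{linear} if $\balpha$ is $\fset_2$-linear on each level, and \emph{effective} if $\alpha$ is computable in deterministic polynomial time.

Since recent inputs affect only recent labels, a decoder needs some assumption about every suffix. We say that a set $A$ of nonnegative integers is \emph{$\rho$-dense at $T$} if
\[
|A \cap [u,T)| \ge \rho\,(T-u) \qquad \text{for all } 0 \le u \le T \, .
\]
The following standard argument shows what we can hope for.

\begin{prop}
\label{prop:singleton}
Let $k \le m$ and $0<\rho<k/m$. For any code, linear or not, and any $T$, there are at least $2^{(k-\rho m)T-m}$ vertices in $L_T$ whose label sequences coincide on a set that is $\rho$-dense at $T$. In particular the distance is at most $1-k/m$.
\end{prop}

\begin{proof}
Choose $A \subseteq [0,T)$ with $|A \cap [u,T)|=\lceil \rho(T-u) \rceil$ for all $u$. The labels in $A$ take at most $2^{m(\rho T+1)}$ values, which gives the first claim. For large $T$ we get distinct $x,x'$ with $d_\Sigma(\balpha(x),\balpha(x')) \le (1-\rho)\,d(x,x')$. Now let $\rho$ tend to $k/m$.
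\end{proof}

Our main result matches both halves of this proposition.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $0<\eta<1$, and let $k \ge 1$ and $m \ge C\eta^{-12}$ be integers with $\rho^*=(1+\eta)k/m<1$. Then there is an effective linear code $\alpha$ on the infinite $2^k$-ary tree, with labels in $\Sigma=\fset_2^m$, such that:
\begin{enumerate}[(i)]
\item $d_\Sigma(\balpha(x),\balpha(x'))>(1-\rho^*)\,d(x,x')$ for all distinct $x,x'$ at the same level.
\item Given $z \in \Sigma^T$, a deterministic algorithm lists, in time polynomial in $T$, all $x \in L_T$ for which $\{t: \balpha(x)_t=z_t\}$ is $\rho^*$-dense at $T$.
\end{enumerate}
The polynomials may depend on $k$, $m$ and $\eta$.
\end{theorem}

Here are three immediate consequences. For any $0<R<1$ and $\ep>0$, taking $k=\lceil Rm \rceil$ gives rate at least $R$ and distance at least $1-R-\ep$ with labels of $O(\ep^{-12})$ bits. Taking $k=1$ and comparing with Proposition~\ref{prop:singleton}, the least label length of an effective binary tree code of distance $\delta$ is $(1+o(1))/(1-\delta)$ as $\delta \to 1$. Finally, we can decode uniquely up to half the distance: if at most a $(1-\rho^*)/2$ fraction of each suffix is corrupted, the true path is on the list, and by (i) no other path is that close to $z$ on every suffix.

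Our intermediate codes will be allowed to lag behind their input. A \emph{stream code} of depth $n$, width $M$ and rate $\nu$, where $\nu$ is a positive real, is a linear map taking a sequence $x$ of bits to symbols $F(x)_t \in \fset_2^M$, $0 \le t<n$, such that $F(x)_t$ depends only on
\[
x[t] = \text{the first $\lfloor \nu t \rfloor$ bits of $x$} \, .
\]
(This is empty for $t \le 0$.) We call it \emph{$(\rho,\ell,\Delta)$-decodable}, and call the integer $\Delta \ge 1$ its \emph{lag}, if there is an algorithm that takes $T \le n$ and sets $Z_0,\ldots,Z_{T-1} \subseteq \fset_2^M$ of size at most $\ell$, and outputs a list such that
\begin{enumerate}[(D1)]
\item the list contains $x[T-\Delta]$ whenever $\{t : F(x)_t \in Z_t\}$ is $\rho$-dense at $T$;
\item if every $Z_t \subseteq \{0\}$, the list contains no nonzero string.
\end{enumerate}
Property (D2) is what will give us the distance. A family of such codes, one for each $n$, is \emph{efficient} if construction, encoding and decoding take deterministic time polynomial in $n$. Constants in $O(\cdot)$ may depend on all parameters other than the depth.

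When a decoder ``guesses'' something, we mean that it tries all possibilities and outputs the union of the resulting lists. To split a sequence into $N$ \emph{streams} is to deal out its bits cyclically. We can always lower the rate from $\nu$ to $\nu'<\nu$, by placing the $b$th bit in position $\lceil b\nu/\nu' \rceil$ and filling the other positions with zeros; this adds at most $\lceil 1/\nu \rceil$ to the lag.

We will often decode several streams in turn, each stopping a little earlier than the one before. The next lemma supplies the stopping times.

\begin{lemma}
\label{lem:times}
Let $\rho \ge 0$ and $0<\ep<1$, and let $S,D \ge 1$ be integers. Suppose that $|A \cap [u,T)| \ge (\rho+\ep)(T-u)-D$ for $0 \le u \le T$. Then, with $T_0=T$, there are times $T_1,\ldots,T_S$ at which $A$ is $\rho$-dense, such that $T_v \le \max(T_{v-1}-D,0)$ for each $v$ and $T-T_S \le 2SD/\ep^S$.
\end{lemma}

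\begin{proof}
Let $\Phi(u)=|A \cap [0,u)|-\rho u$, let $u_v=\max(T_{v-1}-D,0)$, and let $T_v$ maximize $\Phi$ on $[0,u_v]$. Then $A$ is $\rho$-dense at $T_v$, and
\[
\ep(T-T_v)-D \le \Phi(T)-\Phi(T_v) \le \Phi(T)-\Phi(u_v) \le T-T_{v-1}+D \, .
\]
The bound on $T-T_S$ follows by induction.
\end{proof}

\section{An ingredient: block codes}
\label{sec:block}

The one substantial result we quote concerns the folded Reed--Solomon codes of Guruswami and Rudra~\cite{GR}. Let $\gamma$ generate the multiplicative group of $\fset_Q$, and for $f \in \fset_Q[X]$ write
\[
f\langle t \rangle = \big( f(\gamma^{\sigma t}), f(\gamma^{\sigma t+1}), \ldots, f(\gamma^{\sigma t+\sigma-1}) \big) \in \fset_Q^\sigma \, .
\]

\begin{theorem}[Guruswami and Wang~\cite{GW}; Kopparty, Ron-Zewi, Saraf and Wootters~\cite{KRSW}]
\label{thm:frs}
Fix $\ep>0$ and integers $\ell \ge 1$ and $\sigma \ge 16\ell/\ep^2$. There is a constant $L$ with the following property. Let $J$ be a nonempty interval with $\sigma|J|<Q$, let $D \ge 1$, and let $Z_t \subseteq \fset_Q^\sigma$ have size at most $\ell$ for $t \in J$. Then at most $L$ polynomials $f$ of degree less than $D$ satisfy $f\langle t \rangle \in Z_t$ for at least $D/\sigma+\ep|J|$ values of $t \in J$. They can be found in deterministic time $Q^{O(1)}$.
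\end{theorem}

The bound on $L$ is from~\cite{KRSW}. The algorithm of~\cite{GW} finds an affine space of dimension $O(\ell/\ep)$ containing these polynomials, and we search it exhaustively. Both papers take $J$ to start at $0$; the general case follows by rescaling $X$. Note also that a nonzero $f$ of degree less than $D$ has $f\langle t \rangle=0$ for fewer than $D/\sigma$ values of $t \in J$.

We will need inner codes that are good at all rates simultaneously. Fix $\eta,\ep \in (0,1)$. A linear map $E:\fset_2^{cW} \to (\fset_2^c)^W$ is \emph{$(\ell,\ell')$-graded} if the following holds for all $1 \le D \le cW$ and all sets $Z_1,\ldots,Z_W$ of size at most $\ell$. At most $\ell'$ vectors $x$ supported on the first $D$ coordinates satisfy
\begin{equation}
\label{eq:graded}
|\{t: E(x)_t \in Z_t\}| \ge (1+\eta)D/c+\ep W \, ,
\end{equation}
and no nonzero one does if every $Z_t \subseteq \{0\}$. To decode $E$ is to list these vectors.

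\begin{lemma}
\label{lem:graded}
\begin{enumerate}[(a)]
\item For every $\ell$ there are $\sigma,\ell'$ such that, whenever $2^q>\sigma W$, there is an $(\ell,\ell')$-graded code with $c=\sigma q$ that can be constructed and decoded in time $2^{O(q)}$.
\item Fix $c \ge (2/\eta)\log(e/\ep)$. For all large $W$ there is a $(1,2^{\lceil 4/\ep \rceil})$-graded code that can be constructed and decoded in time $2^{O(W^2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\sigma=\lceil 64\ell/\ep^2 \rceil$, read $x$ as the coefficients of a polynomial $f$ over $\fset_{2^q}$ in order of increasing degree, and let $E(x)_t=f\langle t \rangle$. If $x$ is supported on the first $D$ coordinates then $\deg f<\lceil D/q \rceil$. Since $\lceil D/q \rceil/\sigma \le D/c+\ep W/2$, Theorem~\ref{thm:frs} applies with $\ep/2$.

For (b) we use the argument of Zyablov and Pinsker~\cite{ZP}. Choose $E$ uniformly at random. Fix $D$, and let $a$ be the ceiling of the right side of~\eqref{eq:graded}. For a fixed word $z$ and a fixed $x \ne 0$, the probability that $E(x)$ agrees with $z$ in at least $a$ places is at most
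\[
\binom Wa 2^{-ca} \le (e/\ep)^a \, 2^{-ca} \le 2^{-ca/(1+\eta)} \le 2^{-D-c\ep W/2} \, .
\]
So with probability at least $1-2^{-c\ep W/2}$, no nonzero $x$ supported on the first $D$ coordinates does this for $z=0$. Linearly independent vectors have independent images, so the probability that $\lceil 4/\ep \rceil$ independent such vectors do it for a common $z$ is at most $2^{cW}2^{-2cW}$. For large $W$ a union bound over $D$ shows that a suitable $E$ exists. We find it, and decode it, by exhaustive search.
\end{proof}

\section{A code over a large alphabet}
\label{sec:outer}

In this section we prove the following.

\begin{prop}
\label{prop:outer}
Fix $0<\rho<1$, $0<\ep \le \rho/10$ and $\ell \ge 1$. There is an efficient family of $(\rho,\ell,O(1))$-decodable stream codes of width $M=\Theta(\log^2 n)$ and rate at least $(\rho-7\ep)M$.
\end{prop}

\subsection{The construction}
Let $K \ge 16/\ep^2$ be a fixed power of $2$, and let $H=\lceil \log n \rceil$. For each \emph{level} $0 \le h \le H$ put
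\[
B_h=K^2 2^h \, , \qquad \rend_h(a)=B_h\big( \lfloor a/B_h \rfloor+2 \big) \, ,
\]
so that $a+B_h<\rend_h(a) \le a+2B_h$. Let $\cP$ be the set of intervals $[a,b)$ such that, for some level $h$,
\[
K2^h \mid a \, , \qquad 2^h \mid b \, , \qquad 0 \le a<b \le \rend_h(a) \, .
\]
Notice that right endpoints lie on a grid $K$ times finer than left endpoints. For $i \le t$ define the \emph{shift}
\[
\psi(t,i) = \text{the number of intervals in $\cP$ containing both $i$ and $t$} \, .
\]
At each level, an interval containing $t$ has at most $2K$ possible left endpoints and $2K^2$ possible right endpoints. Hence $\psi \le \Psi:=4K^3(H+1)$. (If $\cP$ were the set of dyadic intervals, $\psi$ would be essentially the shift of~\cite{DO,Wang}.)

Let $\sigma=\lceil 16\ell/\ep^2 \rceil$, $r=\lfloor (\rho-5\ep)\sigma \rfloor$ and $R=r/\sigma$, so that $\rho-6\ep \le R \le \rho-5\ep$. Let $s=\lceil \Psi/\ep \rceil$, and let $Q=2^q$ be the least power of $2$ greater than $\sigma n$. The rate will be $\nu=rsq$. For each positive multiple $i$ of $K$, read the $\nu K$ bits of $x[i]$ that are not in $x[i-K]$ as $s$ polynomials $x_{i,0},\ldots,x_{i,s-1} \in \fset_Q[X]$ of degree less than $rK$. Set $x_{0,v}=0$. The symbol at time $t$ is
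\begin{equation}
\label{eq:code}
F(x)_t = \sum_{\substack{i \le t \\ K \mid i}} \; \sum_{v=0}^{s-1} w^{\,v+\psi(t,i)} \, \big( X^{ri} x_{i,v} \big)\langle t \rangle \, ,
\end{equation}
a polynomial in a formal variable $w$, of degree less than $s+\Psi$, with coefficients in $\fset_Q^\sigma$. The width is $M=\sigma(s+\Psi)q=\Theta(\log^2 n)$, and $\nu/M=Rs/(s+\Psi) \ge \rho-7\ep$.

\subsection{Schedules}
The decoder will cut the input into chunks, and recover each chunk from its own interval of received symbols. Let $T \le n$ be a positive multiple of $K$. A \emph{schedule} consists of a partition of $[0,T)$ into chunks $I_l=[a_l,a_{l+1})$ whose endpoints are multiples of $K$, together with disjoint nonempty intervals $J_l=[b_l,c_l) \subseteq [0,T)$ in increasing order, such that for every $l$:
\begin{enumerate}[(S1)]
\item $b_l \ge a_{l+1}-K$, and no $[a,b) \in \cP$ has $a_l<a<a_{l+1}$ and $b>b_l$;
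\item either $c_l \le a_{l+1}$, or $[a_{l+1},c_l) \in \cP$.
\end{enumerate}
The first condition says that, seen from $J_l$ or later, all the inputs in $I_l$ have arrived and have the same shift. The second will separate $I_l$ from the chunks after it. A schedule \emph{suits} a set $A$ if
\begin{equation}
\label{eq:suits}
|A \cap J_l| \ge R\,|I_l|+\ep\,|J_l| \qquad \text{for all } l \, .
\end{equation}

\begin{lemma}
\label{lem:schedule}
There is a set $\Gamma$ of $O(\log n)$ integers, computable from $T$ in polynomial time, with the following property. If $|A \cap [u,T)| \ge (R+4\ep)(T-u)$ for every multiple $u$ of $K$ in $[0,T]$, then some schedule with all its endpoints in $\Gamma$ suits $A$.
\end{lemma}

\begin{proof}
Give an interval $J$ the \emph{score} $\mu(J)=|A \cap J|-\ep|J|$. Scores are additive, and each point contributes at most $1$ in absolute value. For a multiple $a$ of $K$ in $[0,T]$, let $\beta(a)$ be the largest $u \le T$ with
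\[
\mu\big([u,T)\big) \ge (R+2\ep)(T-a) \, .
\]
Every multiple $u$ of $K$ with $a \le u \le a+\ep(T-a)$ satisfies this inequality, because $(R+3\ep)(1-\ep) \ge R+2\ep$. The function $\beta$ is nondecreasing, and by maximality the two sides differ by at most $1$ when $u=\beta(a)$.

Call a dyadic interval $U$, with left endpoint $a<T$, \emph{small} if $|U|=K$ or $K<|U| \le \ep(T-a)/2$. The maximal small intervals partition $[0,T)$. Each has $|U|>\ep(T-a)/4$, since its parent is not small, and so there are $O(\log n)$ of them. Fix one, say $U=[a,a')$, and let $V=[\beta(a),\beta(a'))$. By the previous paragraph,
\begin{equation}
\label{eq:V}
\mu(V) \ge (R+2\ep)|U|-1 \, , \qquad \beta(a) \ge a \, , \qquad \beta(a) \ge a+2|U| \ \text{ if } |U|>K \, .
\end{equation}
We will cut $U$ into chunks and find their intervals inside $V$. As the intervals $V$ are disjoint and increasing, this suffices.

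Let $g=\max(1,|U|/K^2)$. For $t \in V$ let $h(t)$ be the least level $h$ with $t<\rend_h(a)$. We claim that, with $h=h(t)$:
\begin{enumerate}[(a)]
\item if $[i,b) \in \cP$ with $i \in U$ and $b>t$, then $K2^h \mid i$;
\item $K2^h$ divides $|U|$, and $K2^h \le \ep|U|/2$ if $h>0$;
\item $g$ divides $2^h$.
\end{enumerate}
For (a) it is enough to show that $\rend_{h'}(i) \le t$ for $h'<h$. If $B_{h'} \ge |U|$, then $\rend_{h'}(i)=\rend_{h'}(a) \le t$. Otherwise $|U|>K$ and $\rend_{h'}(i) \le a'+B_{h'} \le a+2|U| \le t$. For (b), the case $h=0$ is clear. If $h>0$ then $t \ge \rend_{h-1}(a)>a+B_h/2$, so $K2^h<2(T-a)/K<8|U|/(\ep K) \le \ep|U|/2$. For (c), if $|U|>K$ then $2|U| \le t-a<2B_h$, so $2^h>|U|/K^2$.

Now proceed greedily. Start with $i=a$, and with $b$ equal to $\beta(a)$ rounded up to a multiple of $g$. While $i<a'$ and $b<\beta(a')$, perform the following round. Let $h=h(b)$. Let $I=[i,i')$, where $i'$ is the least multiple of $K2^h$ greater than $i$; by (b), $I \subseteq U$. Let $\bar b=\min(\rend_h(a),\beta(a'))$, and look for the least multiple $c$ of $2^h$ in $(b,\bar b]$ with $\mu([b,c)) \ge R|I|$. If there is one, \emph{record} the chunk $I$ with the interval $[b,c)$, and replace $i,b$ by $i',c$. If there is none, \emph{skip} the interval $[b,\bar b)$, replacing $b$ by $\bar b$.

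Each recorded pair satisfies~\eqref{eq:suits}. It satisfies (S1) by~\eqref{eq:V} and (a). It satisfies (S2) because $K2^h \mid i'$, $2^h \mid c$, and $c \le \rend_h(a) \le \rend_h(i')$.

Suppose the process stops with $i<a'$. Then $V$ consists of an initial piece of length less than $g$, whose score is at most $|U|/K$, followed by the recorded and skipped intervals. Each of these has score less than $R|I|+2^h$, since its score was below $R|I|$ at most $2^h$ steps before its end. Let $h^*$ be the level of the last round. The levels never decrease, and they increase after each skip. At each level, every recorded chunk except perhaps the first has length exactly $K2^h$. We can therefore add up the scores as follows, using (b).
\begin{itemize}
\item The terms $R|I|$ of the recorded rounds and the last round total at most $R|U|$.
\item The terms $R|I|$ of the other rounds total at most $\sum_{h<h^*}K2^h \le \ep|U|/2$.
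\item The terms $2^h$ of recorded rounds with $|I|=K2^h$ total at most $|U|/K$.
\item The other terms $2^h$, at most two for each level, total at most $4 \cdot 2^{h^*} \le 4|U|/K$.
\end{itemize}
Thus $\mu(V) \le (R+\ep/2+6/K)|U|$. Since $|U| \ge K$ and $7/K<\ep$, this contradicts~\eqref{eq:V}. So the recorded chunks cover $U$.

By (c), all the recorded endpoints are multiples of $g$ in $[a,T]$, and there are at most $4K^2/\ep+1$ such multiples. Let $\Gamma$ be the union of these sets over all $U$.
\end{proof}

\subsection{The decoder}
Fix a schedule. For each $l$ and each $0 \le v<s$, \emph{task $(l,v)$} is to find
\[
f_{l,v}=\sum_{i \in I_l, \; K \mid i} X^{r(i-a_l)} x_{i,v} \, ,
\]
a polynomial of degree less than $r|I_l|$ which determines these $x_{i,v}$. For $l \ge 1$ let $\delta_l$ be the number of intervals $[a_l,b) \in \cP$ with $b>b_l$. Define offsets $o_0=0$ and $o_l=\delta_1+\cdots+\delta_l$. We perform the tasks in increasing order of $v+o_l$, breaking ties in favor of smaller $l$.

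\begin{lemma}
\label{lem:order}
For $t \in J_l$, the coefficient of $w^{v+\psi(t,a_l)}$ in $F(x)_t$ equals $(X^{ra_l}f_{l,v})\langle t \rangle$ plus a linear function of the answers to earlier tasks.
\end{lemma}

\begin{proof}
An input position $i \le t$ contributes to this coefficient only through $x_{i,v'}$, where $v'=v+\psi(t,a_l)-\psi(t,i)$. Say that $i \in I_j$. If $j=l$ then $v'=v$ by (S1), and these terms sum to $(X^{ra_l}f_{l,v})\langle t \rangle$.

If $j<l$, then $v'-v$ is the number of intervals of $\cP$ that contain $t$ and have left endpoint in $(i,a_l]$. By (S1) such an endpoint is one of $a_{j+1},\ldots,a_l$. Since $t \ge b_l$, the number is at most $\delta_{j+1}+\cdots+\delta_l$. So $v'+o_j \le v+o_l$, and task $(j,v')$ is earlier.

If $j>l$, then $v-v'$ is the number of intervals of $\cP$ that contain $t$ and have left endpoint in $(a_l,i]$. Since $t<b_{l+1}$, they include all those counted by $\delta_{l+1},\ldots,\delta_j$. They also include $[a_{l+1},c_l)$, which is in $\cP$ by (S2) because $a_{l+1} \le i \le t<c_l$, and which is not counted by $\delta_{l+1}$ because $c_l \le b_{l+1}$. So $v'+o_j<v+o_l$, and again task $(j,v')$ is earlier.
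\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Suppose $A=\{t:F(x)_t \in Z_t\}$ is $\rho$-dense at $T_0$. Let $T$ maximize $\Phi(u)=|A \cap [0,u)|-(R+4\ep)u$ among the multiples of $K$ in $[0,T_0]$. Then $A$ and $T$ satisfy the hypothesis of Lemma~\ref{lem:schedule}, and $\ep(T_0-T) \le \Phi(T_0)-\Phi(T) \le K$. It therefore suffices to recover $x[T-K]$, and we may assume $T>0$. The decoder guesses $T$ and a schedule with endpoints in $\Gamma$. There are at most $8^{|\Gamma|}=n^{O(1)}$ such schedules, each with $O(\log n)$ chunks.

It then performs the tasks in order. In task $(l,v)$, it converts each $z \in Z_t$, for $t \in J_l$, into a proposed value of $f_{l,v}\langle t \rangle$: it takes the coefficient in Lemma~\ref{lem:order}, subtracts the earlier answers' contribution, and divides coordinatewise by $(X^{ra_l})\langle t \rangle$. Using Theorem~\ref{thm:frs}, it finds the at most $L$ polynomials of degree less than $r|I_l|$ that match a proposed value at $R|I_l|+\ep|J_l|$ or more times $t \in J_l$. It branches on these candidates. In each branch it deletes from the sets $Z_t$, $t \in J_l$, every $z$ whose proposed value disagrees with the chosen candidate.

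If the schedule suits $A$ and all choices so far are correct, then no true symbol has been deleted, and $f_{l,v}$ is a candidate by~\eqref{eq:suits}. This gives (D1). If every $Z_t \subseteq \{0\}$ then, inductively, the only possible candidate in each task is $0$. This gives (D2).

It remains to count branches. Suppose a task has two or more candidates. A rejected one coincides with the chosen one at fewer than $R|I_l|$ times in $J_l$, so more than $\ep|J_l|$ elements get deleted. The sets $Z_t$, $t \in J_l$, start with at most $\ell|J_l|$ elements in all. Hence along any branch this happens at most $\ell/\ep$ times for each $l$, however large $s$ is. The number of branches is thus $L^{O(\log n)}=n^{O(1)}$.
\end{proof}

\section{Reducing the alphabet}
\label{sec:reduce}

In ordinary concatenation, a block that is too badly corrupted for the inner code is worth nothing, and a clean block is worth no more than a barely decodable one. We want a block in which a fraction $a$ of the symbols survive to yield about a fraction $a$ of the outer symbols in it.

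Fix $\eta,\ep \in (0,1)$, and let $f=\lceil 1/\ep \rceil$. Define $0=f_0<f_1<\cdots<f_G=f$ by
\[
f_{j+1}=\min\big(f, \lfloor (1+\eta)f_j \rfloor+1\big) \, .
\]
Then $G \le 2+\log_{1+\eta}f$. Let $N=\lceil G/\eta \rceil$.

\begin{lemma}
\label{lem:stagger}
Let $F$ be a $(\rho,\ell',\Delta)$-decodable stream code of depth $n$, width $M$ and rate $\nu \ge 1$, and suppose $\rho'=(1+\eta)^2(\rho+3\ep) \le 1$. Let $E$ be an $(\ell,\ell')$-graded code with $c \le \eta M$ and $W=\lceil fM/c \rceil$. Then there is a $(\rho',\ell,O(\Delta W))$-decodable stream code of depth $n$, width $M'=(N+G)c$, and rate $\nu'$ with
\[
\frac{\nu'}{M'} \ge \frac{1}{(1+\eta)^2} \, \frac{\nu}{M} \, .
\]
It is efficient if $F$ is efficient and $E$ can be constructed and decoded in time polynomial in $n$.
\end{lemma}

\begin{proof}
Split the input into streams $x^1,\ldots,x^N$ and encode each with $F$. Divide the time axis of $F$ into \emph{frames} $[\tau f,(\tau+1)f)$, and divide each frame into \emph{pieces} $[\tau f+f_{j-1},\tau f+f_j)$ for $1 \le j \le G$. For each frame $\tau$ form $N+G$ \emph{packets}. Packet $u$ is the concatenation, for $j=1,\ldots,G$, of the symbols of $F(x^{u-j})$ in piece $j$, padded to $cW$ bits; streams with indices outside $[1,N]$ are zero. Encode each packet with $E$, and send the $N+G$ codewords in parallel during the interval $[(\tau+1)W,(\tau+2)W)$. The first $W$ symbols are zero.

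Since $W \ge f$, this defines a stream code of depth $n$ and rate $\nu'=N\nu f/W$. The bound on $\nu'/M'$ follows from $cW \le (1+\eta)fM$ and $N+G \le (1+\eta)N$.

Piece $j$ of stream $v$ lies in packet $v+j$. The later pieces of that packet come from streams before $v$. Once those streams are known we can subtract their contribution, leaving the encoding of a vector supported on the first $f_jM$ coordinates. Let $a_\tau$ be the fraction of the times in $[(\tau+1)W,(\tau+2)W)$ at which the true symbol is in the received set, and call piece $j$ of frame $\tau$ \emph{good} if
\[
a_\tau \ge (1+\eta)f_j/f+\ep \, .
\]
This does not depend on $v$. As $M/c \le W/f$, it implies~\eqref{eq:graded} with $D=f_jM$. So decoding $E$ gives, for each time in the piece, a set of at most $\ell'$ symbols, and if the piece is good this set contains the true symbol of $F(x^v)$.

Let $j$ be the last good piece of frame $\tau$, or $0$ if there is none. Then $j<G$ and piece $j+1$ is not good. Using $f_{j+1} \le (1+\eta)f_j+1$, we see that the number of times in good pieces is
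\[
f_j \ge f\left( \frac{a_\tau}{(1+\eta)^2}-2\ep \right) \, .
\]
Now suppose the agreement set is $\rho'$-dense at $T$; we may assume $T \ge 2W$. The frames $\tau<\tau_0=\lfloor T/W \rfloor-1$ have been received in full, and $a_\tau+\cdots+a_{\tau_0-1} \ge \rho'(\tau_0-\tau)-1$ for each such $\tau$. Hence the union $A'$ of their good pieces satisfies
\[
|A' \cap [u,f\tau_0)| \ge (\rho+\ep)(f\tau_0-u)-2f \qquad \text{for } 0 \le u \le f\tau_0 \, .
\]
Apply Lemma~\ref{lem:times} with $S=N$ and $D=\Delta+2f$, and guess the times $T_1,\ldots,T_N$ that it provides. For $v=1,\ldots,N$ in turn, form the sets above, run the decoder of $F$ at time $T_v$, and guess $x^v[T_v-\Delta]$ from its list. The gaps between the $T_v$ ensure that the earlier streams' symbols are known on every frame that meets $[0,T_v)$.

We recover every stream up to time $f\tau_0-O(\Delta)$, which gives (D1) with lag $O(\Delta W)$. If the received sets are contained in $\{0\}$ then, inductively, so are all the sets passed to $F$, and (D2) follows. Since $N$ is constant, there are polynomially many guesses.
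\end{proof}

Two applications bring the width down to a constant. Because the $f_j$ grow geometrically, this constant is only polylogarithmic in $1/\rho$, which is what will let us treat the binary tree.

\begin{prop}
\label{prop:long}
There is an absolute constant $C_0$ such that the following holds. Fix $0<\eta \le 1/400$ and $0<\rho<1$, and let $\ep=\eta\rho$. Fix an integer $M \ge C_0\eta^{-3}\log^2(1/\ep)$ and a rational $0<\nu \le (1-25\eta)\rho M$. Then there is an efficient family of $(\rho,1,O(\log^2 n))$-decodable stream codes of width $M$ and rate $\nu$, for all depths $n \ge 2$.
\end{prop}

\begin{proof}
We may assume that $n$ is large, since a code can be truncated, and that $\eta$ and $\rho$ are given to the algorithms as constants. Let $c_2=\lfloor M/(N+G) \rfloor$. For large $C_0$ we have $c_2 \ge (2/\eta)\log(e/\ep)$, and so $(N+G)c_2 \ge (1-\eta)M$. Let $\ell_2=2^{\lceil 4/\ep \rceil}$, and let $\sigma$ and $\ell_1$ be given by Lemma~\ref{lem:graded}(a) for $\ell=\ell_2$. Put
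\[
\rho_2=\frac{\rho}{(1+\eta)^2}-3\ep \, , \qquad \rho_1=\frac{\rho_2}{(1+\eta)^2}-3\ep \ge (1-10\eta)\rho \, .
\]

Start with the $(\rho_1,\ell_1,O(1))$-decodable code of Proposition~\ref{prop:outer}, of width $M_1=\Theta(\log^2 n)$. Apply Lemma~\ref{lem:stagger} with the code of Lemma~\ref{lem:graded}(a), where $2^q$ is the least power of $2$ greater than $\sigma fM_1$. The result has width $\Theta(\log\log n)$ and is $(\rho_2,\ell_2,O(\log^2 n/\log\log n))$-decodable. Apply Lemma~\ref{lem:stagger} again with the code of Lemma~\ref{lem:graded}(b) and $c=c_2$. Here $W=\Theta(\log\log n)$, so exhaustive search takes time $n^{o(1)}$. The result is $(\rho,1,O(\log^2 n))$-decodable, has width at most $M$, and has rate at least
\[
(\rho_1-7\ep)(1+\eta)^{-4}(1-\eta)M \ge (1-25\eta)\rho M \, .
\]
Pad the width to $M$ and lower the rate to $\nu$.
\end{proof}

\section{The tree code construction and the main theorem}
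\label{sec:construction}

We call the codes of Proposition~\ref{prop:long} \emph{long codes}. To prove Theorem~\ref{thm:main} we must remove their lag and their dependence on the depth. After rescaling $\eta$, it is enough to treat rational $\eta \le 1/400$ and $\rho^*=(1+40\eta)k/m<1$. Set
\[
\rho=\frac{k}{(1-34\eta)m} \, , \quad \ep=\eta\rho \, , \quad s=\lceil 1/\eta \rceil \, , \quad S=s^8 \, , \quad \nu=\frac kS \, , \quad M=\left\lfloor \frac{m}{(s+1)^8} \right\rfloor .
\]
Then $1/m \le \rho$ and $\rho+2\ep \le \rho^*$. If $m \ge C\eta^{-12}$ for a large enough $C$, we have
\[
M \ge C_0\eta^{-3}\log^2(1/\ep) \, , \qquad 2^{\eta M} \ge 24m^3 \, , \qquad M \ge (1-9\eta)m/S \, .
\]
The last inequality gives $\nu \le (1-25\eta)\rho M$, so long codes of width $M$ and rate $\nu$ exist.

Regard the input as a sequence of bits, of which $k$ are \emph{delivered} at each step, and split it into $S$ streams. In any $j$ consecutive steps a stream receives at most $\nu j+1$ bits, and its first $\lfloor \nu t \rfloor$ bits are delivered before step $t$. In particular a long code can be applied to a stream as it arrives. To \emph{start} a long code at time $u$ is to apply it, from then on, to the stream with its first $\lfloor \nu u \rfloor$ bits removed.

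For the shortest distances we use a variant of Schulman's random convolutional code~\cite{Schulman96}.

\begin{lemma}
\label{lem:short}
For each stream and each $n$, one can find in time $2^{O(n)}$ a linear \emph{short code} of horizon $n$ with the following properties. Its symbol at step $t$ lies in $\fset_2^M$ and depends only on the bits of the stream delivered at steps up to $t$. If the first nonzero bit of the stream is delivered at step $p$, then for every $1 \le j \le n$, fewer than $\rho j$ of the symbols in $[p,p+j)$ are zero.
\end{lemma}

\begin{proof}
Say that the $b$th bit of the stream is delivered at step $\tau(b)$, and note that $\tau(b+k)=\tau(b)+S$. Choose independent uniform vectors $g(i,d) \in \fset_2^M$ for $i \in \mathbb Z/k$ and $0 \le d<n$. Let the symbol at step $t$ be the sum of $g(b \bmod k,\,t-\tau(b))$ over the nonzero bits $b$ with $0 \le t-\tau(b)<n$.

Fix a stream whose first nonzero bit is $b_0$, and let $p=\tau(b_0)$. The vector $g(b_0 \bmod k,d)$ occurs exactly once in the symbol at step $p+d$, and in no earlier symbol. So the symbols in $[p,p+n)$ are independent and uniform. By periodicity we need consider only $k \le m$ values of $b_0$. Let $a=\lceil \rho j \rceil$, so that $\nu j \le (1-\eta)Ma$. Each $a$ arises from at most $2/\rho \le 2m$ values of $j$. The probability of failure is therefore at most
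\[
m \sum_{j=1}^n 2^{\nu j+1} \binom ja 2^{-Ma} \le 4m^2 \sum_{a \ge 1} \big( em\,2^{-\eta M} \big)^a \le 8em^3 \, 2^{-\eta M}<1 \, .
\]
We find a good choice by exhaustive search.
\end{proof}

We now define eight codes $F_1,\ldots,F_8$ of width $M$ for each stream, which we call \emph{slots}. Let $\Lambda=\lceil 1/\ep \rceil+1$. \emph{Epoch} $1$ is the interval $[0,\Lambda^2)$, and epoch $i \ge 2$ is $[\Lambda^{i-1},\Lambda^{i+1})$. Epochs of the same parity are disjoint. With a constant $C_1$ to be chosen below, put
\[
n_i=\Lambda^{i+1} \, , \qquad n_i'=\lceil C_1\log^2 n_i \rceil \, , \qquad n_i''=\lceil C_1\log^2(2n_i') \rceil \, .
\]
Associate four codes with epoch $i$:
\begin{enumerate}[(1)]
\item the long code of depth $n_i$, started at time $0$;
\item the long code of depth $2n_i'$, started afresh at each even multiple of $n_i'$;
\item the same code, started afresh at each odd multiple of $n_i'$;
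\item the short code of horizon $n_i''$.
\end{enumerate}
During epoch $i$, the current symbols of these four codes fill slots $1$ to $4$ if $i$ is odd, and slots $5$ to $8$ if $i$ is even. A slot is zero whenever this leaves it undefined.

Sending the slots side by side would divide the rate by $8$, so we add them instead. Index the streams as $x^v$ for $v \in \{1,\ldots,s\}^8$, and let $\be_1,\ldots,\be_8$ be the standard basis vectors. For $u \in \{1,\ldots,s+1\}^8$ let
\begin{equation}
\label{eq:sum}
y^u_t=\sum_{j=1}^8 F_j\big(x^{u-\be_j}\big)_t \, ,
\end{equation}
omitting terms whose index is out of range. The label $\balpha(x)_t$ is the tuple of all the $y^u_t$, padded to $m$ bits. This code is linear. It is effective because the epochs containing $t$ have $n_i=O(t+1)$ and $n_i''=O((\log\log n_i)^2)$.

The point of~\eqref{eq:sum} is that the decoder may choose which slot to use. For any $j$,
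\begin{equation}
\label{eq:peel}
y^{v+\be_j}_t = F_j(x^v)_t+\sum_{j' \ne j} F_{j'}\big(x^{v+\be_j-\be_{j'}}\big)_t \, ,
\end{equation}
and every stream in the last sum has a larger $j$th coordinate than $v$. So if we decode the streams in decreasing order of their $j$th coordinates, we can cancel that sum and see $F_j(x^v)$ alone.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (ii). Suppose $A=\{t:\balpha(x)_t=z_t\}$ is $\rho^*$-dense at $T$. Let $i \ge 1$ be least with $T \le n_i$. We use the four slots of epoch $i$, and treat the times before that epoch as erased; that is, we give the component decoders empty sets there. Let $A'$ be what remains of $A$. If $i \ge 2$ then $T>\Lambda^i$, so the at most $\Lambda^{i-1}$ erased times make up at most an $\ep$ fraction of any interval $[u,T)$ that meets them. Thus $A'$ is $(\rho+\ep)$-dense at $T$.

Say that a stream is \emph{known up to $u$} if we have its bits delivered before step $u$. We claim that the following holds for a suitable $C_1$. Suppose all streams are known up to $u$, and on the unerased times in $[u,T)$ slot $j$ holds a long code of depth $n \ge T-u$ started at $u$. Then, with polynomially many guesses, we can learn all streams up to $T-C_1\log^2 n$.

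To see this, let $\Delta$ be the lag of that code. Apply Lemma~\ref{lem:times} to $A' \cap [u,T)$, with the origin moved to $u$ and with $D=\Delta+\lceil 3/\nu \rceil$, and guess the resulting times $T_1,\ldots,T_S \in [u,T]$. Take the streams in decreasing order of their $j$th coordinates. When we reach the $l$th stream, the earlier ones are known up to $T_l$, so~\eqref{eq:peel} gives a received word for slot $j$ on $[u,T_l)$ that is correct on $A'$. Run the decoder of the long code at $T_l$, and guess from its list. We then have at least the first $\nu(T_l-\Delta)-2$ bits of the stream, so it is known up to $\max(T_l-D,u) \ge T_{l+1}$. At the end all streams are known up to $T_S-D=T-O(\log^2 n)$. The implied constant does not involve $n_i'$ or $n_i''$, and we take it as $C_1$.

Apply the claim first to code (1), with $u=0$. All streams are then known up to $T-n_i'$. Next let $u$ be the largest multiple of $n_i'$ that is at most $T-n_i'$, or $0$ if $T<n_i'$. Then $T-u<2n_i'$, and one of codes (2) and (3) is started at $u$. A second application of the claim gives all streams up to $p=\max(T-n_i'',0)$.

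Finally use the slot of code (4), taking the streams in the order appropriate to it. For each stream, cancel the earlier ones by~\eqref{eq:peel}, and try all $2^{O(n_i'')}$ values of its remaining bits. Keep those values whose encoding agrees with the received word on at least $\rho(T-t)$ unerased times in $[t,T)$, for every $t \in [p,T)$. The true value is kept. We thus obtain, in polynomial time, a list containing $x$. Discarding the entries that fail the condition in (ii) completes the algorithm.

For (i), observe first that if $z=0$ then the list contains no nonzero vertex. In the two applications of the claim this follows inductively from (D2). In the last stage it follows from Lemma~\ref{lem:short}, applied at the step that delivers the first nonzero bit of the stream being tried.

Now suppose (i) fails. By linearity there is an $x \in L_T$, first nonzero in position $p<T$, such that $A=\{t:\balpha(x)_t=0\}$ has $|A \cap [p,T)| \ge \rho^*(T-p)$. Let $\Phi(u)=|A \cap [0,u)|-\rho^* u$. This function increases on $[0,p]$, and $\Phi(T) \ge \Phi(p)$, so its last maximizer $T'$ on $[0,T]$ is greater than $p$. Then $A$ is $\rho^*$-dense at $T'$. By (ii), the list for the zero word of length $T'$ contains the nonzero vertex $(x_0,\ldots,x_{T'-1})$, a contradiction.
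\end{proof}

\section{Related questions, and codes with four labels}
\label{sec:connex}

Moore and Schulman observed that their conjecture, with a constant suggested by their computations, would give a binary tree code with $14$ labels. Three labels cannot give positive distance~\cite{CS}. Once high rate is available, four can be reached effectively.

\begin{cor}
\label{cor:four}
There is an effective linear code on the infinite binary tree with four labels and positive distance.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eta=1/2$ and $m=2k$ for a large constant $k$, obtaining distance $1/4$. Sibling vertices have distinct labels, so $\balpha(x)_t$ is an injective linear function of $x_t$ plus a function of the earlier inputs. For each $t$ choose $k$ coordinates of the label on which this injection is invertible. The map from $x$ to the sequence of chosen coordinates preserves tree distance, and it can be inverted in polynomial time. Using it to rename the vertices, we may assume that $\balpha(x)_t=(x_t,\pi_t)$ with $\pi_t \in \fset_2^k$.

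On the binary tree, group the input bits into blocks $x_0,x_1,\ldots$ of length $k$. Label the $j$th step of block $t$ with its own input bit and the $j$th bit of $\pi_{t-1}$, where $\pi_{-1}=0$. Consider two vertices at tree distance $d \ge 1$ whose label sequences differ in $D$ places; clearly $D \ge 1$. Starting from the block in which they part, the pair $(x_t,\pi_t)$ has been sent in full for at least $d/k-2$ consecutive blocks, and it differs for at least a quarter of these. Each label involves only two blocks, so $8D \ge d/k-2$. Hence $D \ge d/(10k)$.
\end{proof}

Several questions remain. Our results do not settle the conjectures of~\cite{MS}. The exponential sums there also have a feature that our codes lack, namely invariance under translation in time. We do not know an effective convolutional tree code with constant alphabet and constant distance. Nor do we know, for a fixed small alphabet, how to match the distance of a random code; Theorem~\ref{thm:main} is sharp only as $m$ grows, and the distance in Corollary~\ref{cor:four} is a small constant.

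Finally, the exponent in our running time and list size depends on the parameters. At its smaller radius, the decoder of~\cite{Wang} runs in near-linear time, and the random codes of~\cite{BE} obey a stronger bound on their lists than we have proved. It would be interesting to obtain either property at the radius of Theorem~\ref{thm:main}.

\end{document}
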